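\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}

\def\ra{\rightarrow}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\oM{{\overline{M}}}
\def\fS{{\mathfrak S}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\sa{{\mathsf a}}
\def\Res{\mathrm{Res}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\ord{\mathrm{ord}}
\def\dv{\mathrm{div}}

\title{Severi varieties of rational curves on cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A rationally connected variety carries many rational curves, and one would
like to know the birational type of the spaces that parametrize them.
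Are these spaces again rationally connected, at least over an
intermediate Jacobian? Or does their Kodaira dimension grow with the degree?
Evidence on both sides comes from:
\begin{itemize}
\item{homogeneous spaces, where the spaces of rational curves are rational \cite{KP};}
\item{curves of degree at most five on cubic threefolds \cite{HRS}, and the main
families on moduli of rank two bundles \cite{Cas}, where the Abel-Jacobi map
gives the maximal rationally connected quotient;}
\item{cubic fourfolds \cite{dJS} and hypersurfaces of degree $(n+1)/2\le d\le n-3$
in $\bP^n$ \cite{Beh}, which carry families that are not uniruled;}
\item{Starr's computation of virtual canonical classes \cite{Sta}, which points to
general type for many Fano hypersurfaces, subject to a conjecture on
the singularities of Kontsevich spaces.}
\end{itemize}

The question already makes sense for del Pezzo surfaces. Here there is no
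intermediate Jacobian, so the first alternative says that the Severi varieties
of rational curves are rationally connected. Testa \cite{Tes} proved that they are
irreducible when the surface has degree at least two. For arithmetic purposes
the multiples of the anticanonical class matter most, since a surface of
Picard rank one has no other classes over its ground field.

We treat cubic surfaces $X\subset\bP^3$ over $\bC$. Let $V_m(X)$ be the
variety of integral curves of geometric genus zero in $|\cO_X(m)|$. It is
irreducible of dimension $3m-1$, and $V_1(X)$ is birational to $X$.
Our main result is Proposition~\ref{prop:main}:
\begin{quote}
For each $m\ge 27$, the Severi variety $V_m(X)$ of a general cubic surface is of general type.
\end{quote}
Along the way we find that {\em every} del Pezzo surface of degree at most three has
infinitely many genus zero Severi varieties of general type (Corollary~\ref{coro:every}).
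Rational connectedness fails as early as it can: for general $X$, the variety $V_2(X)$ dominates a
Calabi-Yau threefold (Proposition~\ref{prop:sextic}). We do not settle the range $3\le m\le 26$.

The proof avoids the singularities of the Kontsevich space of $X$. A conic bundle
structure turns a rational curve into a cover of $\bP^1$, together with a splitting of five of its
fibers. Spaces of such data are finite over a smooth stack, and in Sections~\ref{sect:basic}
and \ref{sect:split} we construct pluricanonical forms on them. In Section~\ref{sect:large}
we use the degeneration of Abramovich-Bertram and Vakil \cite{AB,Vak2} to bring
$V_m(X)$ within reach of this construction.

\section{Basic properties of maps to $\bP^1$}
\label{sect:basic}

Fix $n\ge 5$ and let $\cM=\overline{\cM}_{0,0}(\bP^1,n)$, a smooth proper stack
of dimension $2n-2$ with normal crossings boundary $\Delta$. The group $\PGL_2$ acts
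through the target. We use the charts of \cite[\S 3]{FP}:
\begin{quote}
Stable maps that are \'etale over $0$ and $\infty$, with orderings of the
fibers $F$ and $G$ over these points, form a $\bG_m$-torsor over an open subset of $\oM_{0,2n}$.
\end{quote}

Functions and top-degree forms may be multivalued, provided some power is a rational
function or a rational pluricanonical form. Constant factors are ignored.
Let $v$ be a divisorial valuation, with value group $\bZ$, on a finite extension of $\bC(\cM)$.
The log discrepancy of a form $\eta$ is $\sa_{\eta}(v)=1+\ord_v(\eta)$. Extended
homogeneously in $v$, it is unchanged when $v$ is prolonged to a larger finite extension.
We write $\sa(v)$ when $\eta$ is a local generator of the canonical sheaf of the stack $\cM$.

The {\em limit} of $v$ is the stable map at a general point of its center. For a node $\nu$
of the limit, $\Delta_{\nu}$ is the corresponding branch of $\Delta$, and $j_{\nu}\le n/2$
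is the smaller of the degrees on the two sides of $\nu$.

\subsection*{Small discrepancies}
The following is an instance of the Reid-Tai method; see \cite{Sta} for its use
on Kontsevich spaces.

\begin{prop} \label{prop:age}
We have $\sa(v)\ge 1$. If $\sa(v)<2$ then one of the following holds:
\begin{itemize}
\item{the center of $v$ is $\PGL_2$-invariant;}
\item{$v$ is unramified over a prime divisor of $\cM$ not contained in $\Delta$.}
\end{itemize}
\end{prop}
\begin{proof}
We first show that each automorphism $\gamma\neq 1$ of a stable map has age at least one.
Choose $0$ and $\infty$ general. Then $\langle\gamma\rangle$ acts faithfully on $F$ and on $G$,
and $\gamma$ has the same cycle type on both. Forgetting $G$ contracts only the tails of degree one,
and sends $G$ to distinct smooth points of the resulting curve $C'$. Hence
$\oM_{0,2n}\ra\oM_{0,n}$ is smooth at our point, with relative tangent space
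$\oplus_{y\in G}T_yC'$. A cycle of length $l$ on $G$ contributes at least $(l-1)/2$
to the age on this space. This suffices unless $\gamma$ is a transposition on $G$.
In that case $\gamma$ has order two and acts nontrivially on $\oM_{0,n}$, which contributes another $1/2$.

Let $w$ be the normalized restriction of $v$ to $\bC(\cM)$, so $\sa(v)$ is $\sa(w)$ times
a ramification index. Prolong $w$ to an \'etale chart, and let $\gamma$ generate the inertia group.
At a general point of the center, take eigencoordinates for $\gamma$ that cut out the center.
The sum of their values is a lower bound for $\sa(w)$, and the invariant ones have integer values. Thus
$$\sa(w)\ge \mathrm{age}(\gamma)+\mathrm{codim}(\text{center},\mathrm{Fix}(\gamma)),$$
with the age taken for a suitable primitive root of unity. In particular $\sa(w)\ge 1$.
If $\sa(v)<2$ then $v$ is unramified over $w$. Moreover, either the center comes from a component of
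the inertia stack, or $\gamma=1$ and the center is a divisor. Components of the
inertia stack and of $\Delta$ are $\PGL_2$-invariant.
\end{proof}

\subsection*{A form and a function}
Write a map with smooth domain as $\phi=f/g$, with $f$ and $g$ binary forms of degree $n$.
Let $df\,dg$ denote the Euclidean volume form on their coefficients. Then
$$\frac{df\,dg}{\Res(f,g)^{1+1/n}}$$
is invariant under scaling, and under $\SL_2$ on both the source and the target. Dividing out by
scaling and the source $\SL_2$ gives a form $\eta_0$ on $\cM$, with no zeros or poles off $\Delta$.
In terms of the leading coefficients $f_0,g_0$ and the roots $x\in F$, $y\in G$, the displayed form equals
$$\frac{df_0}{f_0}\,\frac{dg_0}{g_0}\,
\frac{\prod_{x<x'}(x-x')\prod_{y<y'}(y-y')}{\prod (x-y)^{1+1/n}}\prod dx\prod dy.$$
Thus $\eta_0=\frac{dt}{t}\wedge\eta'$, where $t$ is any rational fiber coordinate on the $\bG_m$-torsor
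and $\eta'$ is a form on $M_{0,2n}$. Along the boundary divisor where $J$ points of $F$ and $j$ points
of $G$ collide, $\eta'$ has log discrepancy
\begin{equation} \label{eqn:w}
\begin{array}{rcl}
w(J,j)&=&J+j-1+\binom{J}{2}+\binom{j}{2}-(1+\frac1n)Jj\\[4pt]
&=&\frac12\left((J-j)^2+J+j\right)-1-\frac{Jj}{n}.
\end{array}
\end{equation}
Setting $J=j$, we recover the canonical class (cf.~\cite{Pan}):
\begin{equation} \label{eqn:K}
\sa_{\eta_0}(v)=\sa(v)+\sum_{\nu}\kappa(j_{\nu})v(\Delta_{\nu}),\qquad
\kappa(j)=\frac{j(n-j)}{n}-2.
\end{equation}

Now fix $\theta\in\bP^1$ and positive integers $p+q=n$. Put $\rho=p/n$ and $\sigma=q/n$.
Consider the finite cover of $\cM$ defined by the splittings
$$\phi^{-1}(\theta)=A\sqcup B,\qquad |A|=p,\ |B|=q.$$
Choose the target coordinate so that $\theta=0$, and factor $f=f_Af_B$ accordingly. The expression
$$u=\frac{\Res(f_A,f_B)}{\Res(f_A,g)^{\sigma^2}\,\Res(f_B,g)^{\rho^2}}$$
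is invariant under $\SL_2$, under $(f_A,f_B,g)\mapsto(sf_A,s'f_B,ss'g)$, and under $g\mapsto g+cf$.
So it is a function on the cover, independent of the choice of coordinate.

\begin{prop} \label{prop:one}
Set
$$h(j)=1-j/2 \quad (j\neq 2),\qquad h(2)=\min\{1/2,\,2(1-2\rho)^2\}.$$
Every divisorial valuation $v$ on this cover satisfies
\begin{equation} \label{eqn:one}
\sa(v)\ge 2v(u)+\sum_{\nu}h(j_{\nu})v(\Delta_{\nu}).
\end{equation}
If the limit of $v$ is \'etale over $\theta$ then
\begin{equation} \label{eqn:etale}
v(u)=-\sum_{\nu}(r_{\nu}-\rho j_{\nu})^2\,v(\Delta_{\nu}),
\end{equation}
where $r_{\nu}$ is the number of points of $A$ on the side of $\nu$ of degree $j_{\nu}$.
\end{prop}
\begin{proof}
Choose the coordinate so that $\theta=0$ and the limit is \'etale over $\infty$ and $1$.
Let $F,G,G'$ be the fibers over $0,\infty,1$, and prolong $v$ to a field over which they are ordered.
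Then $v$ determines a stable $3n$-pointed curve. Each edge $\epsilon$ of its dual tree has a
length $\ell_{\epsilon}$, the value of $v$ on the smoothing parameter.

The domain of the limit is already stable when marked by $G\cup G'$. No point of $F$
specializes on it to a point of $G\cup G'$. Hence there are two kinds of edges.
\begin{itemize}
\item{Edges subdividing a node $\nu$, of total length $v(\Delta_{\nu})$. One side of such an edge contains
$j=j_{\nu}$ points of $G$ and $j$ points of $G'$.}
\item{Edges with one side containing at least two points of $F$ and nothing else. For these we put $j=0$.}
\end{itemize}
Let $r$ and $s$ count the points of $A$ and $B$ on the side just specified, and put $\mu=r+s-j$.

The product $\oM_{0,2n}\times\bP^1_t$ is log canonical with respect to its boundary, and $w(0,1)=0$.
Therefore
\begin{equation} \label{eqn:tree}
\sa_{\eta_0}(v)\ge\sum_{\epsilon}\ell_{\epsilon}\,w(r+s,j).
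\end{equation}

Write $[P,Q]$ for the product of the differences between points of $P$ and points of $Q$.
Taking $f_A$ and $f_B$ monic, the equation $f=g$ on $G'$ gives $g_0^n=[G',F]/[G',G]$. Hence
$$u=[A,B]\,[A,G]^{-\sigma^2}[B,G]^{-\rho^2}[G',G]^{\rho\sigma}[G',F]^{-\rho\sigma}.$$
This is a unit on $M_{0,3n}$. Its order along a boundary divisor is found by counting colliding pairs, so
\begin{equation} \label{eqn:u}
v(u)=\sum_{\epsilon}\ell_{\epsilon}\,(r-\rho j)(s-\sigma j).
\end{equation}
In the \'etale case only edges of the first kind occur, all with $\mu=0$. This proves (\ref{eqn:etale}).

In general, (\ref{eqn:K}), (\ref{eqn:tree}), and (\ref{eqn:u}) bound $\sa(v)-2v(u)$ from below by a
linear combination of the $\ell_{\epsilon}$. For an edge of the second kind the coefficient is
$$\tfrac12(\mu^2+\mu)-1-2rs\ge \tfrac{\mu}{2}-1\ge 0.$$
For an edge of the first kind it is
$$1+\mu\left(\tfrac12-\tfrac jn\right)+\tfrac12\big((r-\rho j)-(s-\sigma j)\big)^2.$$
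This is at least $1-j/2$, since $\mu\ge -j$ and $j\le n/2$. Suppose $j=2$. If $\mu\ge -1$ the coefficient is at least $1/2$.
If $\mu=-2$ then $r=s=0$, and it is at least $2(1-2\rho)^2$.
\end{proof}

\section{Covers with five split fibers}
\label{sect:split}

Fix distinct points $\theta_1,\ldots,\theta_5\in\bP^1$ and integers $0<p_i<n$. Let $Y$ be the space of
degree $n$ maps $\phi:\bP^1\ra\bP^1$ that are \'etale over the $\theta_i$, together with splittings
$$\phi^{-1}(\theta_i)=A_i\sqcup B_i,\qquad |A_i|=p_i,$$
up to automorphisms of the source. We impose the conditions
\begin{equation} \label{eqn:hyp}
n\ge 41,\qquad |2p_i-n|\le 1\ \ (i\le 4),\qquad n\le 3p_5\le n+1.
\end{equation}

\begin{prop} \label{prop:Y}
Under the assumptions (\ref{eqn:hyp}), each irreducible component of $Y$ is of general type.
\end{prop}
\begin{proof}
Let $\rho_i,u_i,h_i$ be the objects of Section~\ref{sect:basic} attached to $(\theta_i,p_i)$, and set
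$$\eta=\frac{\eta_0}{u_1u_2u_3u_4u_5}.$$
We will find $\varepsilon>0$ such that
\begin{equation} \label{eqn:goal}
\ord_v(\eta)\ge\varepsilon\, v(\Delta)
\end{equation}
for every divisorial valuation $v$ on a component of $Y$. This suffices. Indeed, the coarse space of
$\cM\setminus\Delta$ is the affine variety $\{\Res\neq 0\}/\PGL_2$, so $\Delta$ is big. By (\ref{eqn:goal}),
the canonical class of a smooth projective model mapping to the coarse space of $\cM$ is then big as well.

By (\ref{eqn:K}) we have
\begin{equation} \label{eqn:ord}
\ord_v(\eta)=\sa(v)-1+\sum_{\nu}\kappa(j_{\nu})v(\Delta_{\nu})-\sum_i v(u_i).
\end{equation}

\subsubsection*{Separating the five fibers}
The deformation space of a stable map to $\bP^1$ is the product of the deformation spaces of its germs along
the connected components of the locus where it is not \'etale \cite[\S 4]{Vak1}.
So near the limit of $v$, the stack $\cM$ has a chart
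$$U_0\times U_1\times\cdots\times U_5.$$
Here $U_i$ governs the map over a neighborhood of $\theta_i$, and $U_0$ governs the rest.
Each $\Delta_{\nu}$ is pulled back from the factor determined by the image of $\nu$.
The $i$th splitting depends only on $U_i$. Hence the branch of the normalization in $Y$ on which $v$ is centered has the form
$$U_0\times W_1\times\cdots\times W_5,$$
with $W_i$ normal and finite over $U_i$.

The divisor of $u_i$ is supported on the boundary and the locus where $A_i$ meets $B_i$.
By (\ref{eqn:etale}) it has the form
$$\dv(u_i)=D_i-\sum_{\nu\not\mapsto\theta_i}d_{i\nu}\Delta_{\nu},\qquad
d_{i\nu}\ge\mathrm{dist}(\rho_ij_{\nu},\bZ)^2,$$
where $D_i$ is a $\bQ$-Cartier divisor coming from $W_i$. Define a divisor $\Theta_i$ on $W_i$, not necessarily effective, by
$$K_{W_i}+\Theta_i=K_{U_i}|_{W_i}+2D_i+\sum_{\nu\mapsto\theta_i}h_i(j_{\nu})\Delta_{\nu}.$$
Apply (\ref{eqn:one}) on the product of $W_i$ with the complement of the boundary in $\prod_{i'\neq i}U_{i'}$.
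It says that $(W_i,\Theta_i)$ has nonnegative log discrepancies. The same then holds for the product
of these five pairs with $U_0$, as one sees on a product of log resolutions. This gives
\begin{equation} \label{eqn:five}
\tfrac12\sa(v)-\sum_i v(u_i)\ge\sum_{\nu}\sum_i d_{i\nu}\,v(\Delta_{\nu}),
\end{equation}
where we extend the notation by setting $d_{i\nu}=h_i(j_{\nu})/2$ when $\nu\mapsto\theta_i$.

\subsubsection*{Bounding the order of $\eta$}
We claim that
\begin{equation} \label{eqn:claim}
\ord_v(\eta)\ge\sum_{\nu}c_{\nu}v(\Delta_{\nu}),\qquad c_{\nu}=\kappa(j_{\nu})+\sum_i d_{i\nu}.
\end{equation}
If $\sa(v)\ge 2$ then $\sa(v)-1\ge\sa(v)/2$, and the claim follows from (\ref{eqn:ord}) and (\ref{eqn:five}).
Otherwise we use Proposition~\ref{prop:age}. If the center is $\PGL_2$-invariant, the limit is \'etale over all
the $\theta_i$, and the claim follows from (\ref{eqn:etale}) and $\sa(v)\ge 1$. In the remaining case the limit
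has no nodes and $\sa(v)=1$. Here $v(u_i)$ is the order of the resultant of two forms with
coefficients in the valuation ring, so it is a nonnegative integer. By (\ref{eqn:one}) it is zero. Hence $\ord_v(\eta)=0$.

\subsubsection*{Positivity of the coefficients}
We have $|\rho_i-\frac12|\le\frac1{2n}$ for $i\le 4$, and $\frac13\le\rho_5\le\frac13+\frac1{3n}$.
The following bounds hold whatever the image of $\nu$.

If $j_{\nu}=1$ then $d_{i\nu}\ge\frac14-\frac1{2n}$ for $i\le4$, and $d_{5\nu}\ge\frac19$. Since $\kappa(1)=-1-\frac1n$,
$$c_{\nu}\ge\tfrac19-\tfrac3n>0.$$
If $j_{\nu}=2$ then all the $d_{i\nu}$ are nonnegative, and $d_{5\nu}\ge(1-2\rho_5)^2\ge\frac19-\frac4{9n}$.
Since $\kappa(2)=-\frac4n$,
$$c_{\nu}\ge\tfrac19-\tfrac{40}{9n}>0.$$
If $3\le j=j_{\nu}\le n/2$ then at most one $d_{i\nu}$ is negative, and
$$c_{\nu}\ge\kappa(j)+\tfrac12\left(1-\tfrac j2\right)=j\left(\tfrac34-\tfrac jn\right)-\tfrac32.$$
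This is concave in $j$ and positive at $j=3$ and $j=n/2$. Thus (\ref{eqn:claim}) implies (\ref{eqn:goal}).
\end{proof}

\section{Structure of families of large degree}
\label{sect:large}

\subsection*{Conic bundles}
Let $\pi:X\ra\bP^1$ be a conic bundle on a smooth projective surface, with five singular fibers
$\pi^{-1}(\theta_i)=L_i+L_i'$. Let $\beta$ be a curve class of degree $n$ over $\bP^1$, and put
$$p_i=\beta\cdot L_i,\qquad e=-K_X\cdot\beta.$$
Let $V$ be a component of the space of unparametrized maps $\bP^1\ra X$ of class $\beta$ that contains a very free curve.
It has dimension $e-1$. Its general member is an immersion, birational onto its image,
transverse to any given curve, and disjoint from any given finite set \cite[II.3]{Kol}.
Composing with $\pi$, and recording the preimages of $L_i$ and $L'_i$, we obtain a rational map $V\dashrightarrow Y$.

\begin{prop} \label{prop:conic}
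If $e=2n-1$ then $V$ is birational to a component of $Y$. If $e=2n$ then $V$ dominates a
component of $Y$, and the fiber over a general point $\phi$ is birational to a base point free pencil
of sections of $S=X\times_{\bP^1,\phi}\bP^1\ra\bP^1$.
\end{prop}
\begin{proof}
The surface $S$ is smooth and rational. Points of the fiber are sections of $S$, of self-intersection $e-2n$,
meeting a prescribed component of each singular fiber. The difference of two of them is linearly equivalent
to a multiple of the fiber class. The multiple is zero, since their self-intersections agree.
So there is at most one such section when $e-2n=-1$. When $e-2n=0$ they lie in a single base point free pencil.
Now compare $\dim V=e-1$ with $\dim Y=2n-2$.
\end{proof}

Let $X$ be the blow-up of $\bP^2$ at points $z_1,\ldots,z_6$, with exceptional curves $L_1,\ldots,L_6$ and line class $L$.
Projection from $z_6$ is a conic bundle as above, provided $z_6$ is not collinear with two of the other points. Put
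$$H=-K_X,\quad E_1=L-L_1-L_2-L_5,\quad E_2=L-L_3-L_4-L_5,$$
so that $E_i^2=-2$ and $E_1\cdot E_2=H\cdot E_i=0$. Given $m\ge27$, choose integers $k_1,k_2$ with
$$k_1+k_2=\lfloor m/2\rfloor,\qquad 0\le k_1-k_2\le1,$$
and consider the class
\begin{equation} \label{eqn:beta}
\begin{array}{rcl}
\beta&=&mH-k_1E_1-k_2E_2\\
&=&k_1(H-E_1)+k_2(H-E_2)+\lceil m/2\rceil H.
\end{array}
\end{equation}
Its invariants are $e=3m$, $n=\lceil 3m/2\rceil$, and
$$p_1=p_2=m-k_1,\qquad p_3=p_4=m-k_2,\qquad p_5=\lceil m/2\rceil.$$
These satisfy (\ref{eqn:hyp}). We have $e=2n-1$ for $m$ odd and $e=2n$ for $m$ even.

\begin{coro} \label{coro:every}
On every del Pezzo surface of degree at most three, there are infinitely many classes whose Severi variety
of rational curves is of general type, and the dimensions of these varieties are unbounded.
\end{coro}
\begin{proof}
On a smooth cubic surface the classes $H-E_i$ are represented by twisted cubics, and $H$ by general
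tangent plane sections. These curves are very free. Smoothing a tree of them gives a very free curve of class $\beta$.
For $m$ odd, Propositions~\ref{prop:Y} and \ref{prop:conic} apply. Surfaces of lower degree are blow-ups
of smooth cubic surfaces, and we pull back $\beta$.
\end{proof}

\subsection*{A surface with two nodes}
Let $X_0$ be the blow-up for which $z_1,z_2,z_5$ and $z_3,z_4,z_5$ are collinear, the points being otherwise
general. Then $E_1$ and $E_2$ are smooth rational curves, and they are sections of $\pi$. The class $H$ maps $X_0$ to a cubic surface with
two nodes, contracting only these curves. General plane sections through a node give very free curves of
class $H-E_i$. As before, we obtain a component $V$ of very free curves of class $\beta$ on $X_0$.
Note that $\beta\cdot E_i=2k_i$, so (\ref{eqn:beta}) shows that $\beta$ is positive on every curve.

Let $V'\ra V$ be an irreducible component of the generically finite cover parametrizing a curve $C$ of $V$ together with
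$k_i$ of the $2k_i$ points of $C$ over $E_i$, for $i=1,2$.

\begin{prop} \label{prop:Vprime}
The variety $V'$ is of general type.
\end{prop}
\begin{proof}
For $m$ odd, $V$ itself is of general type by Propositions~\ref{prop:Y} and \ref{prop:conic}.

Suppose $m$ is even, and write $k=k_1$. Over a general point of the relevant component of $Y$, the pencil of
Proposition~\ref{prop:conic} gives a morphism $\psi:S\ra\bP^1$. Let $E\simeq\bP^1$ be the preimage
of $E_1$ in $S$, so $\psi|_E$ has degree $2k$. We claim that $\psi|_E$ is simply branched.

A fiber of $\psi$ has the form $C'+Z_1+\cdots+Z_l$. Here $C'$ is a section, and the $Z_i$ are distinct components of
singular fibers of $S$; each is transverse to $E$. The map $C'\ra X_0$ has anticanonical degree $e-l$.
It is birational onto its image. Indeed, a general $\phi$ has no nontrivial factorization, so otherwise $C'$ would be
the preimage of a section $\Sigma$ of $\pi$, and we would have $\beta\cdot\Sigma=0$.

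Suppose this fiber lies over a branch point of $\psi|_E$, and contains ramification of total degree $\tau$.
As the point of $Y$ varies, the maps $C'\ra X_0$ move in a family of dimension $e-2$. We use the standard
estimate for families with tangency conditions (cf.~\cite[\S 2]{CH}). At a general member, the Jacobian determinant
embeds the tangent space of the family in
$$\Gamma(C',\omega_{C'}(-K_{X_0}))=\Gamma(\cO_{\bP^1}(e-l-2)).$$
The resulting sections vanish to order at least $c-1$ at a point of contact of order $c$ with $E$. They vanish to order at least $c$
if the point also lies on some $Z_i$, since its image in $X_0$ is then fixed. These orders add up to $\tau$.
Hence $e-2\le e-l-1-\tau$, so $\tau\le1$ as claimed.

Thus $\psi|_E$ has $4k-2$ branch points and monodromy $\fS_{2k}$. The curve parametrizing $k$-element subsets of its
fibers is irreducible, with canonical divisor of degree
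$$-2\binom{2k}{k}+(4k-2)\binom{2k-2}{k-1}=(k-2)\binom{2k}{k}>0.$$
So $V'$ is generically finite over a family of curves of genus at least two with base of general type.
The total space of such a family is of general type \cite{Vie}.
\end{proof}

\begin{prop} \label{prop:main}
Let $m\ge27$. For a general cubic surface $X$, the Severi variety $V_m(X)$ is of general type.
\end{prop}
\begin{proof}
Over a dense open subset of $(\bP^2)^6$, the varieties $V_m(X)$ have birational models forming a smooth projective family.
By invariance of plurigenera \cite{Siu}, it is enough to find one member of general type. Choose a smooth
pointed curve $(T,0)$ mapping to $(\bP^2)^6$ and meeting this open set, such that the resulting family of blow-ups $\cX\ra T$
has special fiber $X_0$.

We now follow \cite{AB,Vak2}. Given a general point of $V'$, attach a copy of $E_i$ to $C$ at each of the $k_i$ chosen points.
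This gives an unramified stable map $D\ra X_0$ of genus zero and class $mH$, without automorphisms. Its normal bundle $N$ has
degree $-1$ on each attached curve, and there is an exact sequence
$$0\ra\cO_C(3m-2)\ra N\ra\cO_{\bP^1}(-1)^{k_1+k_2}\ra0,$$
where the last term is supported on the attached curves. Hence $h^1(N)=0$ and $h^0(N)=3m-1$. The relative space of stable maps is therefore smooth over $T$ at this point,
of relative dimension $3m-1=\dim V'$.

Let $\cV\ra T$ be the component through this point. Its special fiber has a component birational to $V'$.
A nearby stable map to a smooth cubic surface $X_t$ has smooth domain, because $E_1$ and $E_2$ are not effective on $X_t$.
It is unramified, hence birational onto its image. By the irreducibility theorem of \cite{Tes},
the general fiber of $\cV\ra T$ is birational to $V_m(X_t)$.

For a projective fibration over a curve with smooth total space, each plurigenus of the general fiber is at least
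the sum of the corresponding plurigenera of the components of a special fiber \cite{Tak}. Apply this to a resolution of $\cV$,
and use Proposition~\ref{prop:Vprime}.
\end{proof}

\section{Structure of the family of sextics}
\label{sect:sextic}

Let $X=\{F=0\}$ be a general cubic surface. The Jacobian of the plane section $X\cap\{\ell=0\}$ has an equation
$y^2=x^3+g_4(\ell)x+g_6(\ell)$, where $g_4$ and $g_6$ are forms of degrees four and six on the dual space $\check{\bP}^3$.
The discriminant defines the dual surface $X^{\vee}$, which is reduced of degree twelve.
Plane sections with a point of order two on the Jacobian are parametrized by
$$Z=\{x^3+g_4(\ell)x+g_6(\ell)=0\}\subset\bP(1,1,1,1,2).$$

\begin{prop} \label{prop:sextic}
The threefold $Z$ has canonical singularities and trivial canonical class, and it is dominated by $V_2(X)$.
In particular, $V_2(X)$ is not rationally connected.
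\end{prop}
\begin{proof}
The sextic $Z$ avoids the singular point of the ambient space, so it is Gorenstein with $\omega_Z\simeq\cO_Z$.
It is normal because the discriminant is reduced.

As $X$ has no Eckardt points, its singular plane sections have type $A_1$, $2A_1$, $3A_1$, $A_2$, or $A_3$.
In each case the Tjurina scheme has length at most three, and it is not collinear when the length is three.
So it imposes independent conditions on linear forms, and the family of plane sections is versal for these singularities.
The base of such a deformation is the quotient of a smooth germ by a Weyl group, branched to order two along the discriminant.
Hence $(\check{\bP}^3,\frac12X^{\vee})$ is klt. Its crepant pull-back to $Z$ has effective boundary, so $Z$ is klt.
Being Gorenstein, $Z$ is canonical, and in particular it is not uniruled.

Consider triples $(K,\ell,Q)$, where $K$ is a cubic form with four nodes $z_1,\ldots,z_4$, the linear form $\ell$
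is nonzero at the $z_i$, and $Q$ is a general quadratic form vanishing at the $z_i$. They depend on $16+4+6$ parameters.
We claim that
$$(K,\ell,Q)\mapsto(K+\ell Q,\ \ell)$$
is dominant. Fix $\ell$, and let $I$ be the ideal of the nodes. The first-order variations of $K$ fill out $I_3$.
This surjects onto the cubic forms modulo $\ell$, since the kernel $\ell I_2$ has dimension six. Variations of $Q$
alone give $\ell I_2$. Finally, for $\xi\in\bC^4$ the variation $\ell\,\partial_{\xi}K$ moves $z_i$ by $-\ell(z_i)\xi$.
Together with the accompanying variation of $Q$, it gives $\ell R$, where $R$ is a quadratic form with
$$R(z_i)=\ell(z_i)\,\partial_{\xi}Q(z_i).$$
These four values are arbitrary, because $Q$ is nondegenerate and the $z_i$ form a basis. The claim follows.

Thus our general $F$ has a five-dimensional family of expressions $F=K+\ell Q$, up to rescaling $\ell$ and $Q$,
and this family dominates $\check{\bP}^3$. The curve $\{F=Q=0\}=\{K=Q=0\}$ is the transform of a conic under the standard Cremona
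involution centered at the $z_i$. So it is a rational sextic, singular exactly at the $z_i$. It determines $Q$, and then $\ell$ is determined
by the condition that $F-\ell Q$ be singular at the $z_i$. Hence the family is birational to $V_2(X)$.

The four-nodal cubic $K$ is the determinant of a symmetric $3\times3$ matrix of linear forms, unique up to equivalence.
Its cokernel gives a point of order two on the Jacobian of $\{K=\ell=0\}=\{F=\ell=0\}$.
This defines the dominant map $V_2(X)\dashrightarrow Z$.
\end{proof}

\begin{ques}
What is the least $m$ for which $V_m(X)$ is of general type? Does Proposition~\ref{prop:main} hold for every smooth cubic surface?
\end{ques}

\begin{thebibliography}{Vak00b}

\bibitem[AB01]{AB}
D.~Abramovich and A.~Bertram, The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbb F_2$,
{\em Contemp. Math.} 276 (2001), 83--88.

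\bibitem[Beh12]{Beh}
R.~Beheshti, Nonuniruledness results for spaces of rational curves in hypersurfaces,
{\em Algebra Number Theory} 6 (2012), 669--687.

\bibitem[Cas04]{Cas}
A.-M.~Castravet, Rational families of vector bundles on curves,
{\em Internat. J. Math.} 15 (2004), 13--45.

\bibitem[CH98]{CH}
L.~Caporaso and J.~Harris, Counting plane curves of any genus,
{\em Invent. Math.} 131 (1998), 345--392.

\bibitem[dJS04]{dJS}
A.~J.~de Jong and J.~Starr, Cubic fourfolds and spaces of rational curves,
{\em Illinois J. Math.} 48 (2004), 415--450.

\bibitem[FP97]{FP}
W.~Fulton and R.~Pandharipande, Notes on stable maps and quantum cohomology,
{\em Proc. Sympos. Pure Math.} 62, Part 2 (1997), 45--96.

\bibitem[HRS02]{HRS}
J.~Harris, M.~Roth, and J.~Starr, Abel-Jacobi maps associated to smooth cubic threefolds, arXiv:math/0202080.

\bibitem[Kol96]{Kol}
J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

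\bibitem[KP01]{KP}
B.~Kim and R.~Pandharipande, The connectedness of the moduli space of maps to homogeneous spaces,
in {\em Symplectic geometry and mirror symmetry}, World Scientific, 2001, 187--201.

\bibitem[Pan97]{Pan}
R.~Pandharipande, The canonical class of $\overline{M}_{0,n}(\bP^r,d)$ and enumerative geometry,
{\em Internat. Math. Res. Notices} (1997), 173--186.

\bibitem[Siu98]{Siu}
Y.-T.~Siu, Invariance of plurigenera, {\em Invent. Math.} 134 (1998), 661--673.

\bibitem[Sta03]{Sta}
J.~Starr, The Kodaira dimension of spaces of rational curves on low degree hypersurfaces, arXiv:math/0305432.

\bibitem[Tak07]{Tak}
S.~Takayama, On the invariance and the lower semi-continuity of plurigenera of algebraic varieties,
{\em J. Algebraic Geom.} 16 (2007), 1--18.

\bibitem[Tes09]{Tes}
D.~Testa, The irreducibility of the spaces of rational curves on del Pezzo surfaces,
{\em J. Algebraic Geom.} 18 (2009), 37--61.

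\bibitem[Vak00a]{Vak1}
R.~Vakil, The enumerative geometry of rational and elliptic curves in projective space,
{\em J. Reine Angew. Math.} 529 (2000), 101--153.

\bibitem[Vak00b]{Vak2}
R.~Vakil, Counting curves on rational surfaces, {\em Manuscripta Math.} 102 (2000), 53--84.

\bibitem[Vie77]{Vie}
E.~Viehweg, Canonical divisors and the additivity of the Kodaira dimension for morphisms of relative dimension one,
{\em Compositio Math.} 35 (1977), 197--223.

\end{thebibliography}

\end{document}
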